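\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Zh}{\hat{\mathbb Z}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\Kr}{\mathcal K_{\mathrm{rat}}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Polynomial averages with multiplicative weights]{Pointwise ergodic theorems for polynomial multiple averages with multiplicative weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
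We prove that the averages
\[
\frac1N\sum_{n\le N}w(n)f_1(T^{P_1(n)}x)\cdots f_k(T^{P_k(n)}x)
\]
converge almost everywhere whenever $P_1,\dots,P_k$ are integer polynomials of distinct degrees and $w$ is a multiplicative function with $|w|\le1$ that has a mean value on every arithmetic progression. This settles a conjecture of Ter\"av\"ainen for polynomials of distinct degrees, where it was known for $w=1$ and for weights obeying a Siegel--Walfisz condition. With no assumption on mean values, we show that the rational Kronecker factor is characteristic for pointwise convergence. The proof rests on a multilinear Weyl inequality that is uniform in $w$, and on the fact that the major arc Fourier coefficients of $w$ at all large scales lie close to a single complex line.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Weighted polynomial ergodic averages}
By a \emph{system} we mean a probability space $(X,\mu)$ with an invertible measure-preserving map $T$. Given polynomials $P_1,\dots,P_k\in\Z[n]$, a weight $w\colon\Z_+\to\C$ and a real number $N\ge1$, set
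\begin{equation}\label{avg}
A_N^w(f_1,\dots,f_k)(x):=\frac1N\sum_{n\le N}w(n)\prod_{i=1}^kf_i(T^{P_i(n)}x).
\end{equation}
Our weights will be \emph{multiplicative}, so that $w(mn)=w(m)w(n)$ for coprime $m,n$, and \emph{$1$-bounded}, so that $|w|\le1$. A weight has \emph{convergent means} if $\frac1N\sum_{n\le N}w(an+b)$ converges for all $a,b\in\Z_+$, and it is \emph{aperiodic} if all of these limits vanish. When $P_1(n)=n$, rotations on finite groups show that convergent means are necessary for \eqref{avg} to converge in every system.

Frantzikinakis and Host \cite{FH} asked whether this condition gives pointwise convergence for the iterates $n,2n$; see also \cite[Problem 12]{Fra}. Ter\"av\"ainen \cite[Conjecture 1.4]{Ter} posed the polynomial version.

\begin{conjecture}\label{conj}
If $w$ is $1$-bounded and multiplicative with convergent means, then \eqref{avg} converges almost everywhere for all $f_1,\dots,f_k\in L^\infty(X)$.
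\end{conjecture}

\subsection{Previous results}
The following cases are the closest to ours.

\begin{theorem}[Known cases]\label{known}
Let $f_1,\dots,f_k\in L^\infty(X)$.
\begin{itemize}
\item[(i)] (Norm convergence) For $w$ as in Conjecture \ref{conj}, the averages \eqref{avg} converge in $L^2(X)$.
\item[(ii)] (No weight) If $w=1$ and the degrees are distinct, they converge almost everywhere.
\item[(iii)] (Siegel--Walfisz weights) Suppose that the degrees are distinct, that $w$ is multiplicative and divisor-bounded, and that for every $A>0$ its sums over $n\le N$ in residue classes to moduli at most $(\log N)^A$ are $O_A(N(\log N)^{-A})$. Then they converge to zero almost everywhere.
\end{itemize}
\end{theorem}

Part (i) is in \cite{FH}, along with pointwise convergence for one linear iterate. Part (ii) is due to Bourgain \cite{Bou} for $k=1$, to Krause, Mirek and Tao \cite{KMT} for the iterates $n,P(n)$, and to Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} in general. Part (iii) is \cite[Theorem 1.6]{Ter}; the same paper treats arbitrary polynomials for the M\"obius function. For the von Mangoldt weight see \cite{KMTT}, and for two linear iterates with a class of arithmetic weights see \cite{FK}.

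The hypothesis in (iii) makes the averages summable in norm along lacunary scales, and it excludes many natural weights. For example, let $\omega(n)$ be the number of distinct prime factors of $n$, and let $2\alpha\notin\Z$. Then $e^{2\pi i\alpha\omega(n)}$ is aperiodic, but its mean up to $N$ has size $(\log N)^{\cos(2\pi\alpha)-1}$. Other aperiodic weights have means that decay arbitrarily slowly.

\subsection{Main result}
Let $\Kr$ be the rational Kronecker factor, which is generated by the functions invariant under some power of $T$.

\begin{theorem}[Main theorem]\label{main}
Let $P_1,\dots,P_k\in\Z[n]$ be nonconstant with distinct degrees, and let $w$ be any $1$-bounded multiplicative function. Let $f_i\in L^{p_i}(X)$, where $1<p_i<\infty$ and $\frac1{p_1}+\dots+\frac1{p_k}=\frac1p\le1$.
\begin{itemize}
\item[(i)] (Characteristic factor) Almost everywhere,
\[
A_N^w(f_1,\dots,f_k)-A_N^w\big(\E(f_1|\Kr),\dots,\E(f_k|\Kr)\big)\to0.
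\]
\item[(ii)] (Pointwise ergodic theorem) If $w$ has convergent means, then $A^w_N(f_1,\dots,f_k)$ converges almost everywhere and in $L^p(X)$.
\item[(iii)] (Aperiodic weights) If $w$ is aperiodic, the limit is zero.
\end{itemize}
\end{theorem}

Some comments are in order.
\begin{enumerate}
\item Part (ii) proves Conjecture \ref{conj} for distinct degrees. We know of no earlier proof even for $k=1$ and $P_1(n)=n^2$. We do not treat repeated degrees, where the conjecture contains the unweighted convergence problem for arbitrary polynomials.
\item Every real-valued $1$-bounded multiplicative function has convergent means (see \cite{FH}), so (ii) applies to all of them.
\item Let $s_1<s_2<\cdots$ enumerate $\{n:\omega(n)\equiv a\bmod b\}$. Applying (iii) to $e^{2\pi ij\omega(n)/b}$ for $0<j<b$ shows that the averages of $\prod_if_i(T^{P_i(s_n)}x)$ converge almost everywhere, to the same limit as the unweighted averages. For $b\ge3$ this is not covered by Theorem \ref{known}.
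\end{enumerate}

\subsection{Overview of proof}
We use the multilinear circle method of \cite{KMT,KMPWW}. It requires a gain on the minor arcs, and a way to sum the major arc contributions over the scales $N$.

\subsubsection{Minor arcs}
Ter\"av\"ainen's generalized von Neumann theorem says that the correlation sequence of $f_1,\dots,f_k$ detects a weight only through polynomial phases. The Weyl inequality of \cite{KMPWW} says that this sequence has small mean on progressions when some $f_j$ lives on the minor arcs. We show that any sequence with these two properties has small bilinear sums, and so is nearly orthogonal to all multiplicative functions (Theorem \ref{weyl}). For polynomial phases themselves, bilinear arguments of this kind go back to Montgomery and Vaughan \cite{MV}; see also \cite{Ter}.

\subsubsection{The weight on major arcs}
The Fourier coefficients of $w$ at rational points depend on $N$, and there is no rate at which they settle down. Proposition \ref{line} shows that, up to a small error in $\ell^2$, they are a scalar multiple of one fixed vector at all large scales and in all short intervals. This is related to the pretentious large sieve and the Lipschitz estimates of \cite{GHS}. We need many moduli and all scales at once, so we give a direct proof.

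\subsubsection{Summing over scales}
Once the scalar is discarded, we are left with an operator on the profinite integers that does not depend on $N$. We control it by combining an $L^p$-improving estimate with an interchange of variational and Lebesgue norms, a technique from \cite[\S9]{KMT}. A sampling inequality lets us do this at every scale. Oscillation in the real variable is handled separately, by orthogonality.

\subsection{Open questions}
Our argument leaves three natural questions open. Does Theorem \ref{main} hold for commuting transformations? Can the exceptional null set be chosen independently of $w$? Does the theorem extend to all nonnegative divisor-bounded weights, normalized by their partial sums?

\section{Notation}

We write $[N]=\{n\in\Z_+:n\le N\}$ and $e(\theta)=e^{2\pi i\theta}$, and $\E_{n\in I}$ denotes an average over a finite set $I$. Let $d_i=\deg P_i$, ordered so that $d_1<\dots<d_k=d$. Implied constants in $\lesssim$ and $O(\cdot)$, and the exponents $c>0$, may depend on the polynomials and on fixed parameters such as $\eps$ and Lebesgue exponents. They never depend on $w$, on the system, or on the scales. In Sections \ref{s:minor} and \ref{s:line} the letter $p$ denotes a prime unless stated otherwise.

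Let $\cR_Q\subset\mathbb Q/\Z$ be the set of fractions with denominator at most $Q$, so that $\#\cR_Q\le Q^2$. The major arcs are
\[
\mathfrak M(R,M):=\{\xi\in\mathbb R/\Z:\|\xi-\beta\|\le R/M\text{ for some }\beta\in\cR_R\}.
\]
We write $Tf=f\circ T$. For a bounded function $\psi$ on $\mathbb R/\Z$ we define $\psi(T)$ by the spectral theorem, with $T$ corresponding to $e(\xi)$. A function $f$ has \emph{no spectrum in} $E$ if $1_E(T)f=0$.

Fix a smooth even $\eta\colon\mathbb R\to[0,1]$ supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Let $S_{\beta,M}$ be the operator with symbol $\eta(M(\xi-\beta))$, and put
\[
\Pi_{Q,M}:=\sum_{\beta\in\cR_Q}S_{\beta,M}.
\]
Since $S_{\beta,M}=\sum_mM^{-1}\hat\eta(m/M)e(-\beta m)T^m$, for $|f|\le1$ we have
\begin{equation}\label{freeze}
|S_{\beta,M}f|\lesssim1,\qquad |T^mS_{\beta,M}f-e(\beta m)S_{\beta,M}f|\lesssim|m|/M.
\end{equation}

The profinite integers $\Zh$ carry Haar probability measure. Let $\cT_Q$ be the span of the characters $e(\beta y)$, $\beta\in\cR_Q$, viewed on $\Zh$ or on $\Z$. For $G\in\cT_Q$, the norm $\|G\|_p$ is taken on $\Zh$; note that $\|G\|_\infty\le Q\|G\|_2$. Norms in $L^p([L])$ use normalized counting measure. For a sequence $(b_N)$ in a normed space $B$, we write
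\[
\|(b_N)\|_{V^\rho(B)}:=\sup_{N_0<\dots<N_J}\Big(\sum_{j}\|b_{N_j}-b_{N_{j-1}}\|_B^\rho\Big)^{1/\rho}.
\]
Finally, $\|\theta\|_u:=\sup_\phi|\E_{n\in[N]}\theta(n)e(\phi(n))|$, where $\phi$ ranges over real polynomials of degree at most $d$.

\section{Quoted estimates and standard reductions}

\begin{theorem}[Quoted estimates]\label{quoted}
The following hold in any system, for any family of nonconstant polynomials with distinct degrees.
\begin{itemize}
\item[(i)] (Generalized von Neumann theorem \cite[Theorem 4.1]{Ter}) If $f_0,\dots,f_k$ and $\theta$ are $1$-bounded, then
\[
\Big|\E_{n\in[N]}\theta(n)\int_Xf_0\prod_{i=1}^kT^{P_i(n)}f_i\,d\mu\Big|\lesssim(N^{-1}+\|\theta\|_u)^c.
\]
\item[(ii)] (Multilinear Weyl inequality \cite[Theorem 6.1]{KMPWW}) Let $\max(2,k)\le p<\infty$ and $2\le R\le N$. If some $f_j$ has no spectrum in $\mathfrak M(R,N^{d_j})$, then
\[
\|A_N^1(f_1,\dots,f_k)\|_1\lesssim R^{-c}\prod_i\|f_i\|_p.
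\]
\item[(iii)] (Ionescu--Wainger theorem for canonical fractions \cite[Theorem 3.3]{KMPWW}) If $1<p<\infty$, $\eps>0$ and $M\ge C_pQ^{C_p}$, then $\Pi_{Q,M}$ has norm $O(Q^\eps)$ on $\ell^p(\Z)$ and on $L^p(X)$.
\item[(iv)] (Variational ergodic theorem \cite[Corollary 3.26]{Bou}) If $\rho>2$, then
\[
\big\|\|(\E_{m\in[M]}T^mf)_M\|_{V^\rho}\big\|_2\lesssim\|f\|_2.
\]
\item[(v)] (Interchange of norms \cite[\S9]{KMT}) If $1\le\rho<r<\infty$, then for any sequence of functions $b_N$ on a measure space,
\[
\big\|\sup_N|b_N|\big\|_r\lesssim\sup_N\|b_N\|_r+\|(b_N)\|_{V^\rho(L^r)}.
\]
\end{itemize}
\end{theorem}

Parts (i)--(iii) are proved on $\Z$ or $\Z^k$, and pass to systems by Calder\'on transference. For (ii) one truncates orbits with a long band-limited cutoff, which preserves the spectral hypothesis after halving $R$. Parts (i) and (ii) both build on Peluse's inverse theorem \cite{Pel}.

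Let $\tilde A_N^w$ be defined like \eqref{avg}, with the sum restricted to $N/2<n\le N$.

\begin{theorem}[Reduced form]\label{reduced}
Let $w$ be $1$-bounded and multiplicative. Let $f_1,\dots,f_k$ be $1$-bounded, with $\E(f_j|\Kr)=0$ for some $j$. Let $\lambda\in[1,2)$ and $\D=\{\lambda2^l:l\in\Z_+\}$. Then $\tilde A^w_N(f_1,\dots,f_k)\to0$ almost everywhere as $N\to\infty$ in $\D$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{reduced}]
Use all rational $\lambda$. For $1$-bounded functions, $\tilde A_N^w-\tilde A^w_{N'}=O(|N/N'-1|+1/N)$, so $\tilde A_N^w\to0$ almost everywhere as $N\to\infty$ through the reals. The identity $A_N^w=\sum_{l\ge0}2^{-l}\tilde A^w_{N/2^l}$ gives the same for $A_N^w$. By multilinearity, (i) holds for bounded functions.

The maximal inequality in the main theorem of \cite{KMPWW} gives
\[
\big\|\sup_N|A_N^w(f_1,\dots,f_k)|\big\|_p\le\big\|\sup_NA_N^1(|f_1|,\dots,|f_k|)\big\|_p\lesssim\prod_i\|f_i\|_{p_i}.
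\]
So (i) extends to $L^{p_i}$ by density. In (ii) and (iii) we may now assume that the $f_i$ are $\Kr$-measurable, and by density that they are all $T^q$-invariant for some $q$. Splitting $n$ into residue classes modulo $q$ proves both claims. Norm convergence follows by dominated convergence.
\end{proof}

\section{Ionescu--Wainger decomposition: reducing to increments}\label{s:iw}

Let $\cS(P',P'')$ be the set of integers with a prime factor in $(P',P'']$. By the upper bound sieve \cite[Chapter 6]{IK}, if $2\le P'\le P''\le N^{1/4}$ then the complement of this set has density $O(\log P'/\log P'')$ in any interval of length at least $N^{3/4}$. Put
\[
w_N:=w\cdot1_{\cS(\exp(\sqrt{\log N}),\,N^{1/4})}.
\]
Then $w-w_N$ is supported on a set of density $O((\log N)^{-1/2})$ in such intervals. It therefore suffices to prove Theorem \ref{reduced} with $w_N$ in place of $w$.

\begin{theorem}[Weighted Weyl inequality]\label{weyl}
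Let $w$ be $1$-bounded and multiplicative, let $2\le R\le\exp(\sqrt{\log N})$, and let $\cA\subset(N/2,N]$ be an arithmetic progression. If some $f_j$ has no spectrum in $\mathfrak M(R,N^{d_j})$, then
\[
\Big\|\frac1N\sum_{n\in\cA}w_N(n)\prod_{i=1}^kT^{P_i(n)}f_i\Big\|_1\lesssim R^{-c_0}\prod_{i=1}^k\|f_i\|_{2k}.
\]
The exponent $c_0>0$ and the implied constant depend only on the polynomials.
\end{theorem}

We prove this in Section \ref{s:minor}. We take $c_0\le1$ small enough to serve for every subfamily of the polynomials, and fix
\[
A:=5/c_0,\qquad B_{k+1}:=0,\qquad B_j:=C_0(B_{j+1}+1)\quad(1\le j\le k),
\]
where the integer $C_0$ is large in terms of $k$ and $c_0$. From now on $Q$ is a large power of two. Define
\[
M_i(Q):=N^{d_i}Q^{-B_i},\qquad A_{N,Q}:=\tilde A_N^{w_N}\big(\Pi_{Q,M_1(Q)}f_1,\dots,\Pi_{Q,M_k(Q)}f_k\big),
\]
and $\D_Q:=\{N\in\D:(\log N)^A\ge Q\}$. Every $N\in\D_Q$ satisfies
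\begin{equation}\label{Nbig}
N\ge\exp(Q^{1/A}),
\end{equation}
so $N$ exceeds any fixed power of $Q$.

\begin{theorem}[Increment estimate]\label{incr}
For $1$-bounded $f_1,\dots,f_k$,
\[
\Big\|\sup_{N\in\D_Q}|A_{N,Q}-A_{N,Q/2}|\Big\|_1\lesssim Q^{-c}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{reduced}, assuming Theorems \ref{weyl} and \ref{incr}]
Let $Q_N$ be the largest power of two not exceeding $(\log N)^A$. The function $(1-\Pi_{Q,M_i(Q)})f_i$ has no spectrum in $\mathfrak M(Q,N^{d_i})$. Telescoping, and using Theorems \ref{weyl} and \ref{quoted}(iii), we get
\[
\|\tilde A^{w_N}_N(f_1,\dots,f_k)-A_{N,Q_N}\|_1\lesssim Q_N^{-c_0/2}\lesssim(\log N)^{-2}.
\]
This is summable over $\D$, so the difference tends to zero almost everywhere.

Next fix $Q_0$. Since $\E(f_j|\Kr)=0$, Birkhoff's theorem shows that for each rational $\beta$ and almost every $x$, the sums of $e(-\beta m)f_j(T^mx)$ over $0\le\pm m\le K$ are $o(K)$. By partial summation, $S_{\beta,M_j(Q_0)}f_j(T^mx)\to0$ as $N\to\infty$, uniformly for $|m|\lesssim N^{d_j}$. Hence $A_{N,Q_0}\to0$ almost everywhere. It follows that
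\[
\limsup_{N\in\D}|\tilde A_N^{w_N}(f_1,\dots,f_k)|\le\sum_{Q>Q_0}\sup_{N\in\D_Q}|A_{N,Q}-A_{N,Q/2}|
\]
almost everywhere. The right side has integral $O(Q_0^{-c})$, and we let $Q_0\to\infty$.
\end{proof}

To prove Theorem \ref{incr} we change one function at a time. This writes $A_{N,Q}-A_{N,Q/2}$ as a sum of $2k$ terms $\tilde A^{w_N}_N(g_1,\dots,g_k)$. Each term has a distinguished index $j$. For $i\ne j$ we have $g_i=\Pi_{Q_i,M_i(Q_i)}f_i$ with $Q_i\in\{Q/2,Q\}$ independent of $N$, while $g_j$ is one of
\begin{align}
&(\Pi_{Q/2,M_j(Q)}-\Pi_{Q/2,M_j(Q/2)})f_j&&\text{(a continuous increment)},\label{cont}\\
&(\Pi_{Q,M_j(Q)}-\Pi_{Q/2,M_j(Q)})f_j&&\text{(an arithmetic increment)}.\label{arith}
\end{align}
In all cases $|g_i|\lesssim Q^2$. The two kinds of increment are estimated in Sections \ref{s:cont} and \ref{s:arith}.

\section{The minor arc estimate: exploiting bilinear structure}\label{s:minor}

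In this section we prove Theorem \ref{weyl}. Call $\phi(n)=\sum_{j\le d}\alpha_jn^j$ \emph{$K$-major} if there is $q\le K$ with $\|q\alpha_j\|\le KN^{-j}$ for $1\le j\le d$. We use two standard facts \cite[Proposition 4.3, Lemma 4.5]{GT}, valid for small $\delta$.
\begin{itemize}
\item (Weyl's inequality) If $N\ge\delta^{-C}$ and $|\sum_{n\in I}e(\phi(n))|\ge\delta N$ for an interval $I\subset[N]$, then $\phi$ is $\delta^{-O(1)}$-major.
\item If $\epsilon\le\delta/4$, $P\ge\delta^{-C}$, and $\|\alpha n^j+\gamma\|\le\epsilon$ for $\delta P$ values $n\in[2P]$, then $\|q\alpha\|\le\epsilon\delta^{-O(1)}P^{-j}$ for some $q\le\delta^{-O(1)}$.
\end{itemize}

\begin{lemma}[Dilates of a polynomial phase]\label{dilate}
Let $P,N/P\ge\delta^{-C}$ with $C$ large, and let $\phi,\psi$ have degree at most $d$. Suppose that for $\delta P$ integers $p\in(P,2P]$ there is an interval $I_p\subset[N/P]$ with $|\sum_{m\in I_p}e(\phi(pm)+\psi(m))|\ge\delta N/P$. Then $\phi$ is $\delta^{-O(1)}$-major.
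\end{lemma}

\begin{proof}
Let $\alpha_j,\gamma_j$ be the coefficients of $\phi,\psi$. Weyl's inequality at scale $N/P$ and the pigeonhole principle give one $q\le\delta^{-O(1)}$ such that $\|q\alpha_jp^j+q\gamma_j\|\le\delta^{-O(1)}(P/N)^j$ for all $1\le j\le d$ and for $\delta^{O(1)}P$ values of $p$. Now apply the second fact for each $j$.
\end{proof}

\begin{lemma}[Bilinear estimate]\label{bil}
Let $\Gamma$ be $1$-bounded and supported in $[N]$, and let $0<\sigma<1/2$. Suppose that
\begin{itemize}
\item[(a)] $|\E_{n\in[N]}\theta(n)\Gamma(n)|\lesssim(N^{-1}+\|\theta\|_u)^c$ for every $1$-bounded $\theta$;
\item[(b)] $|\sum_{n\in\cA}\Gamma(n)|\le\sigma N$ for every progression $\cA$.
\end{itemize}
If $1/\sigma\le P\le\sqrt N$ and $a_p,b_m$ are $1$-bounded, then
\[
\Big|\sum_{P<p\le2P}\sum_ma_pb_m\Gamma(pm)\Big|\lesssim\sigma^{c_1}N,
\]
where $c_1>0$ depends only on $d$ and the exponent in (a).
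\end{lemma}

\begin{proof}
Suppose that the left side is at least $\delta N$, with $\delta$ small. We must show that $\sigma\ge\delta^{O(1)}$. As $\sigma\ge1/P$, we may assume that $P\ge\delta^{-C}$ for a large $C$. Below, $p$ and $p'$ are primes in $(P,2P]$, and $\omega_P(n)$ counts the prime factors of $n$ in this range.

We have $\sum_{n\le N}4^{\omega_P(n)}\lesssim N$, so the sum of $1+\omega_P(n)$ over the $n\le N$ with $\omega_P(n)>1/\delta$ is $O(2^{-1/\delta}N)$. Discarding these $n$ and applying (a), we obtain:
\begin{itemize}
\item[($*$)] If $|\theta|\le1+\omega_P$ and $|\sum_n\theta(n)\Gamma(n)|\ge\delta^{O(1)}N$, then $\|\theta\|_u\ge\delta^{O(1)}$.
\end{itemize}

\emph{Step 1: introducing a major arc phase.} By Cauchy--Schwarz in $m\le N/P$,
\[
\sum_{p,p'}a_p\overline{a_{p'}}\sum_m\Gamma(pm)\overline{\Gamma(p'm)}\ge\delta^2NP.
\]
Collect the terms with $p'm=n$. The coefficient of $\overline{\Gamma(n)}$ is at most $P\omega_P(n)$ in modulus. So ($*$) gives a polynomial $\phi$ with
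\begin{equation}\label{onephase}
\Big|\sum_{p,p'}a_p\overline{a_{p'}}\sum_{m\le N/p'}\Gamma(pm)e(\phi(p'm))\Big|\ge\delta^{O(1)}NP.
\end{equation}
The same argument with $pm=n$ replaces $\Gamma(pm)$ here by $1_{pm\le N}\,e(\psi(pm))$ for some polynomial $\psi$. Fix a suitable $p$ by the pigeonhole principle, and apply Lemma \ref{dilate} in the variable $p'$. It shows that $\phi$ is $\delta^{-O(1)}$-major, with denominator $q$, say.

\emph{Step 2: removing the phase.} Since $p>q$, the function $n\mapsto e(\phi(p'n/p))$ on multiples of $p$ in $[N]$ is a function of $n\bmod q$ times a function with derivative at most $\delta^{-O(1)}/N$. Partition $[N]$ into intervals of length about $\delta^{C'}N$, with $C'=O(1)$ large, and split these into residue classes modulo $q$. On each cell the phase is constant up to an error $\delta^{C'-O(1)}$. For given $p,p'$, the cutoff $m\le N/p'$ divides at most one interval. So \eqref{onephase} and the pigeonhole principle give a cell $\cA$ and unimodular numbers $\epsilon_p$ with
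\[
\sum_p\epsilon_p\sum_{n\in\cA,\ p\mid n}\Gamma(n)\ge\delta^{O(1)}N.
\]

\emph{Step 3: removing the divisibility condition.} Put $\theta(n)=1_\cA(n)\sum_p\epsilon_p(1_{p\mid n}-1/p)$, so that $|\theta|\le1+\omega_P$. By (b), either $\sigma\ge\delta^{O(1)}$ and we are done, or $|\sum_n\theta(n)\Gamma(n)|\ge\delta^{O(1)}N$. In the second case ($*$) gives a polynomial $\phi'$ with
\begin{equation}\label{typeI}
\sum_p\Big|\sum_{n\in\cA}(1_{p\mid n}-1/p)e(\phi'(n))\Big|\ge\delta^{O(1)}N.
\end{equation}
Then either $|\sum_{n\in\cA}e(\phi'(n))|\ge\delta^{O(1)}N$, or for $\delta^{O(1)}P$ primes $p$ the sum over the multiples of $p$ in $\cA$ is at least $\delta^{O(1)}N/P$ in modulus. Expand the congruence condition defining $\cA$ in additive characters and pigeonhole on the character. Weyl's inequality or Lemma \ref{dilate} then shows that $\phi'$ is $\delta^{-O(1)}$-major, with denominator $q'$, say.

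On each residue class modulo $qq'$, the function $1_\cA e(\phi')$ has total variation at most $\delta^{-O(1)}$. The partial sums of $1_{p\mid n}-1/p$ along such a class are bounded, because $p>qq'$. So the left side of \eqref{typeI} is at most $\delta^{-O(1)}P\le\delta^{-O(1)}\sqrt N$. This is a contradiction for large $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
We may assume that $R$ is large and that $\|f_i\|_{2k}\le1$. By duality it suffices to bound $\sum_nw_N(n)\Gamma(n)$, where
\[
\Gamma=1_\cA\Gamma_0,\qquad\Gamma_0(n)=\int_Xf_0\prod_{i=1}^kT^{P_i(n)}f_i\,d\mu,\qquad|f_0|\le1.
\]
By H\"older's inequality, $|\Gamma|\le1$. We check the hypotheses of Lemma \ref{bil}.

Truncating $f_1,\dots,f_k$ at height $K$ changes $\Gamma_0$ by $O(1/K)$. So Theorem \ref{quoted}(i) gives (a) for $\Gamma_0$, with a smaller exponent. Also $\|\theta1_\cA\|_u\lesssim(N^{-1}+\|\theta\|_u)^{1/2}$, as one sees by smoothing the endpoints of $\cA$ and expanding $1_\cA$ in linear phases. This gives (a) for $\Gamma$.

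For (b), consider a progression in $(N/2,N]$ with modulus $q$. If $q>R^{1/4}$ we use the trivial bound. Otherwise it suffices to bound $\sum_{n\le N'}e(bn/q)\Gamma_0(n)$ for $N/3\le N'\le N$. If $d_1\ge2$, we adjoin the polynomial $n$ and the function $e(by/q)$ on the product of $X$ with the rotation on $\Z/q\Z$. If $P_1$ is linear with leading coefficient $a$, we multiply $f_1$ by $e(by/(aq))$ on $X\times\Z/aq\Z$ instead. In both cases the twist is absorbed, and the $j$th function has no spectrum in $\mathfrak M(R^{1/2},(N')^{d_j})$. Theorem \ref{quoted}(ii) gives (b) with $\sigma=R^{-c}\ge1/R$.

Let $1/\sigma\le P'<P''\le N^{1/4}$, and let $w'$ be any $1$-bounded multiplicative function. Write $\omega'(m)$ for the number of prime factors of $m$ in $(P',P'']$. Ramar\'e's identity
\[
w'(n)1_{\cS(P',P'')}(n)=\sum_{pm=n,\ P'<p\le P''}\frac{w'(p)w'(m)}{1+\omega'(m)}
\]
holds unless $p^2\mid n$ for some $p\in(P',P'']$. There are $O(N/P')$ such $n\le N$, and both sides are always $1$-bounded. Applying Lemma \ref{bil} on dyadic ranges of $p$, we get
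\begin{equation}\label{ramare}
\Big|\sum_{n\in\cS(P',P'')}w'(n)\Gamma(n)\Big|\lesssim(\sigma^{c_1}\log P''+\sigma)N.
\end{equation}

If $\log N\le\sigma^{-c_1/2}$, apply \eqref{ramare} to $w$ with the range that defines $w_N$. Otherwise take $P'=1/\sigma$ and $P''=\exp(\sigma^{-c_1/2}/4)$. The complement of $\cS(P',P'')$ then has density $O(\sigma^{c_1/4})$, so \eqref{ramare} gives $\sum_nw'(n)\Gamma(n)=O(\sigma^{c}N)$ for every $w'$. This finishes the proof, since $w$ and $w-w_N$ are both multiplicative.
\end{proof}

\section{Continuous increments: applying orthogonality}\label{s:cont}

\begin{proposition}\label{p:cont}
If $g_j$ is given by \eqref{cont}, then $\|\sup_{N\in\D_Q}|\tilde A_N^{w_N}(g_1,\dots,g_k)|\|_2\lesssim Q^{-1}$.
\end{proposition}

\begin{proof}
Write $M=M_j(Q)$ and $\psi(t)=\eta(t)-\eta(2^{B_j}t)$. Then $g_j=\sum_{\beta\in\cR_{Q/2}}h_{N,\beta}$, where $h_{N,\beta}$ is the result of applying the symbol $\psi(M(\xi-\beta))$ to $f_j$. As $\psi$ vanishes near the origin, $\sum_{N\in\D_Q}\|h_{N,\beta}\|_2^2\lesssim1$. So it suffices to prove, for $h=h_{N,\beta}$, that
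\begin{equation}\label{contgoal}
\|\tilde A_N^{w_N}(g_1,\dots,g_{j-1},h,g_{j+1},\dots,g_k)\|_2\lesssim Q^{-3}\|h\|_2.
\end{equation}
Choose a smooth $\tilde\psi$ that equals $1$ on the support of $\psi$ and is supported in $2^{-B_j-2}\le|t|\le2$. Let $\Psi$ be the operator with symbol $\tilde\psi(M(\xi-\beta))$, so that $h=\Psi h$. By \eqref{Nbig}, this symbol vanishes on $\mathfrak M(R,N^{d_j})$ for $R=Q^{B_j/2}$, and $R\le\exp(\sqrt{\log N})$.

\emph{Step 1: removing the higher degrees.} Split $(N/2,N]$ into $W=Q^{B_{j+1}+2k+5}$ equal intervals. On each of them, \eqref{freeze} lets us replace $g_i(T^{P_i(n)}x)$, for $i>j$, by a linear combination of the phases $e(\beta_iP_i(n))$, $\beta_i\in\cR_Q$. The coefficients are bounded and independent of $n$. The total error has $L^2$ norm
\[
O(Q^{2k+B_{j+1}}W^{-1}\|h\|_2)=O(Q^{-5}\|h\|_2).
\]
Each product of these phases has period at most $Q^k$. Splitting into residue classes, we bound the left side of \eqref{contgoal} by $O(Q^{-5}\|h\|_2+WQ^{5k}\sup\|Uh\|_2)$, where $U$ ranges over the operators
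\[
Uh=\frac1N\sum_{n\in\cA}w_N(n)\Big(\prod_{i<j}T^{P_i(n)}g_i'\Big)T^{P_j(n)}\Psi h
\]
with $\cA\subset(N/2,N]$ a progression and $|g_i'|\le1$. We shall show that $\|U\|_{2\to2}\lesssim Q^{-c_0B_j/4}$. This gives \eqref{contgoal} when $C_0$ is large.

\emph{Step 2: the operator norm.} The kernel $\kappa$ of $\Psi$ obeys $|\kappa(m)|\lesssim M^{-1}(1+|m|/M)^{-2}$. Truncate it to $|m|\le N^{d_j}$ and call the resulting operator $U'$. In any system, $U-U'$ has norm $O(Q^{-B_j})$ on $L^2$ and on $L^\infty$.

The values $U'h(T^yx)$, $y\in[N^{d_j}]$, involve only an orbit segment of length $O(N^{d_j})$. Copy this segment into a cyclic group of order comparable to $N^{d_j}$. Since we may average over $x$ afterwards, it suffices to bound $U'$ on that group.

The values $P_j(n)$, $n\in(N/2,N]$, are $\gtrsim N^{d_j-1}$ apart, and $M\ge N^{d_j-1}$. So the matrix entries of $U'$ are $O(N^{-d_j})$, and $\|U'\|_{1\to\infty}\lesssim1$ for the normalized measure. Theorem \ref{weyl}, applied to $P_1,\dots,P_j$, gives
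\[
\|U'\|_{\infty\to1}\lesssim R^{-c_0}+Q^{-B_j}\lesssim Q^{-c_0B_j/2}.
\]
The Riesz--Thorin theorem now gives the claim.
\end{proof}

\section{The weight on major arcs: one profile for all scales}\label{s:line}

Let $Z$ be large, put $h=(\log2)/Z$ and $\varphi=h^{-1}1_{[-h/2,h/2]}$, and define the short averages
\[
\cL_u(a):=\sum_{n\ge1}\frac{a(n)}n\,(\varphi*\varphi)(u-\log n).
\]
If $e^u\ge Z^{20}$ and $a\in\cT_Z$, then expanding the square gives $\cL_u(|a|^2)\lesssim\|a\|_2^2$.

\begin{proposition}[Profile of a multiplicative function]\label{line}
Let $0<\gamma\le1$, let $Z$ be large in terms of $\gamma$, and put $H=Z^\gamma$. For every $1$-bounded multiplicative $w$ there is a $1$-bounded function $F$ on $\Zh$, continuous almost everywhere and multiplicative on $\Z_+$, with the following property. For each $u\ge H^3$ there is a number $\mu_u=O(1)$ such that
\[
\Big|\cL_u(wa)-\mu_u\int_{\Zh}Fa\Big|\lesssim H^{-1/10}\|a\|_2\qquad\text{for all }a\in\cT_Z.
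\]
\end{proposition}

The point is that $F$ does not depend on $u$. Put $z=Z^{30}$, $z_1=z^H$ and $z_2=z^{H^2}$. Let $V_0,V_1,V_2$ be the products of $1-1/p$ over $p\le z$, over $z<p\le z_1$ and over $z_1<p\le z_2$. An integer is \emph{$y$-rough} if it has no prime factor up to $y$. In this section $\chi$ runs over the primitive Dirichlet characters of conductor at most $Z$. Define
\[
g_\chi(u):=\frac1{V_0}\sum_{r\ z\text{-rough}}\frac{w(r)\chi(r)}r\,(\varphi*\varphi)(u-\log r).
\]

\begin{lemma}[One exceptional character]\label{exc}
There are $\chi_0$ and $t_0\in\mathbb R$ such that, for $u\ge H^3/2$ and $0\le s\le H^{1/4}\log z$, we have $g_{\chi_0}(u)=O(1)$ and
\[
\Big(\sum_{\chi\ne\chi_0}|g_\chi(u)|^2\Big)^{1/2}+|g_{\chi_0}(u-s)-e^{-it_0s}g_{\chi_0}(u)|\lesssim H^{-1/8}\log Z.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: factorization.} Write $r=r_1r_2r_3$, where the prime factors of $r_1,r_2,r_3$ lie in $(z,z_1]$, $(z_1,z_2]$ and $(z_2,\infty)$ respectively. Then $g_\chi=\nu_{1,\chi}*\nu_{2,\chi}*\varphi*\Phi_\chi$, where
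\[
\nu_{i,\chi}=V_i\sum_{r_i}\frac{w\chi(r_i)}{r_i}\delta_{\log r_i},\qquad
\Phi_\chi(v)=\frac1{V_0V_1V_2}\sum_{r_3}\frac{w\chi(r_3)}{r_3}\varphi(v-\log r_3).
\]

The Bombieri--Davenport large sieve \cite{BD} states that if $b_n$ is supported on the $y$-rough integers in an interval of length $J$, then
\[
\sum_{q\le y}\log(y/q)\sum_{\psi\bmod q\text{ primitive}}\Big|\sum_nb_n\psi(n)\Big|^2\lesssim(J+y^2)\sum_n|b_n|^2.
\]
Taking $y=z_2$, and using the sieve bound for the number of rough integers, we get
\begin{equation}\label{ls}
\sum_\chi|\Phi_\chi(v)|^2\lesssim1\qquad(v\ge10\log z_2).
\end{equation}
For all $v$ we have the trivial bound $|\Phi_\chi(v)|\lesssim Z\log z_2\lesssim Z^4$.

Each $|\nu_{i,\chi}|$ is dominated by a probability measure $\nu_i$ that does not depend on $\chi$. Let $U=(\log Z)^2\log z_2$. By Rankin's trick with exponent $1/\log z_2$, the measure $\nu_1*\nu_2$ gives mass $O(e^{-(\log Z)^2})$ to $(U,\infty)$. In view of the trivial bound, this tail contributes $O(Z^{-1})$ to everything below. Since $U=o(H^3)$, the rest of each convolution meets $\Phi_\chi$ only where \eqref{ls} applies. In particular $g_{\chi_0}(u)=O(1)$ for any choice of $\chi_0$.

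Write $\nu_{2,\chi}=V_2\delta_0+\nu'_\chi$. By \eqref{ls} and Minkowski's inequality, the atom contributes $O(V_2)=O(1/H)$ to the $\ell^2$ norm of $(g_\chi(u))_\chi$. It remains to study $k_\chi*\Phi_\chi$, where $k_\chi:=\nu_{1,\chi}*\nu'_\chi*\varphi$.

The integers that occur in $\nu_\chi'$ are $z_1$-rough and exceed $z_1$. So the upper bound sieve gives $\|\nu'_\chi*\varphi\|_\infty\lesssim V_2/\log z_1\lesssim1/\log z_2$. As $\|\nu'_\chi*\varphi\|_1\le1$, we obtain
\begin{equation}\label{l2}
\|\nu_\chi'*\varphi\|_{L^2(\mathbb R)}^2\lesssim1/\log z_2.
\end{equation}

\emph{Step 2: repulsion.} With the convention $\hat\nu(t)=\int e^{-itv}\,d\nu(v)$, the Euler product gives
\[
|\hat\nu_{1,\chi}(t)|\lesssim e^{-D(\chi,t)},\qquad D(\chi,t):=\sum_{z<p\le z_1}\frac{1-\operatorname{Re}w(p)\chi(p)p^{-it}}p.
\]
Let $(\chi_0,t_0)$ minimize $D$ subject to $|t_0|\le Z^{10}$. For $|t|\le Z^{10}$, put $\psi=\chi\overline{\chi_0}$ and $\tau=t-t_0$. The triangle inequality for the pretentious distance gives
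\[
4D(\chi,t)\ge\sum_{z<p\le z_1}\frac{1-\operatorname{Re}\psi(p)p^{-i\tau}}p
=\log H-\log\Big|L_z\Big(1+\frac1{\log z_1}+i\tau,\psi\Big)\Big|+O(1),
\]
where $L_z$ is the Dirichlet $L$-function with the Euler factors at $p\le z$ removed. By \cite[Lemma 4.1]{Kou}, if $\operatorname{Re}s>1$ and both the modulus of $\psi$ and $|\operatorname{Im}s|$ are at most $z$, then
\[
|L_z(s,\psi)|\lesssim1+\frac{1_{\psi\text{ principal}}}{|s-1|\log z}.
\]
Hence for $|t|\le Z^{10}$ we have
\begin{equation}\label{repel}
|\hat\nu_{1,\chi}(t)|\lesssim H^{-1/8}\quad\text{unless }\chi=\chi_0\text{ and }|t-t_0|\le H^{-1/2}/\log z.
\end{equation}

\emph{Step 3: Plancherel.} Since $|\hat k_\chi(t)|\le|\hat\varphi(t)|\lesssim Z/|t|$, the frequencies $|t|>Z^{10}$ contribute $O(Z^{-8})$ to $\|k_\chi\|_2^2$. So \eqref{l2} and \eqref{repel} give $\|k_\chi\|_2^2\lesssim H^{-1/4}/\log z_2$ for $\chi\ne\chi_0$.

The same bound holds for $k_{\chi_0}(\cdot-s)-e^{-it_0s}k_{\chi_0}$. Indeed, its Fourier transform is $(e^{-its}-e^{-it_0s})\hat k_{\chi_0}(t)$, and the first factor is $O(H^{-1/4})$ on the interval excluded in \eqref{repel}.

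Up to the negligible tail, all of these kernels are supported in $[-1,3U]$. By Cauchy--Schwarz and \eqref{ls},
\[
\sum_{\chi\ne\chi_0}|k_\chi*\Phi_\chi(u)|^2\lesssim Z^{-1}+\frac{H^{-1/4}}{\log z_2}\int_{-1}^{3U}\sum_\chi|\Phi_\chi(u-v)|^2\,dv\lesssim H^{-1/4}(\log Z)^2.
\]
The difference for $\chi_0$ is bounded in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{line}]
Functions in $\cT_Z$ factor through $\Omega=\prod_{p\le z}\Z_p$. Almost every element of $\Omega$ is uniquely of the form $mv$, where $m\in\Z_+$ has all its prime factors at most $z$ and $v\in\Omega^\times$. Under Haar measure, $m$ has probability $V_0/m$, and $v$ is uniform and independent of $m$. Define
\[
F(mv):=w(m)m^{-it_0}\overline{\chi_0}(v),
\]
and set $F=0$ on the remaining null set. This function is locally constant off that closed null set, and it is multiplicative on $\Z_+$.

For $a\in\cT_Z$, expand $a(mv)=\sum_\chi a_m(\chi)\chi(v)$. Orthogonality gives
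\[
\sum_m\frac{V_0}m\sum_\chi|a_m(\chi)|^2=\|a\|_2^2,\qquad
\int Fa=\sum_m\frac{V_0}mw(m)m^{-it_0}a_m(\chi_0).
\]
Writing $n=mr$ with $r$ $z$-rough, we also have
\[
\cL_u(wa)=\sum_m\frac{V_0}mw(m)\sum_\chi a_m(\chi)g_\chi(u-\log m).
\]
The mean of $\log m=\sum_{p^\nu\mid n,\,p\le z}\log p$ is $O(\log z)$, both under $\cL_u$ and under Haar measure. So the event $\log m>H^{1/4}\log z$ has mass $O(H^{-1/4})$. By Cauchy--Schwarz it contributes $O(H^{-1/8}\|a\|_2)$ to both $\cL_u(wa)$ and $\int Fa$.

For the other $m$, Lemma \ref{exc} gives
\[
\sum_\chi a_m(\chi)g_\chi(u-\log m)=g_{\chi_0}(u)m^{-it_0}a_m(\chi_0)+O\Big(H^{-1/8}\log Z\Big(\sum_\chi|a_m(\chi)|^2\Big)^{1/2}\Big).
\]
Sum over $m$ using Cauchy--Schwarz, and take $\mu_u=g_{\chi_0}(u)$.
\end{proof}

\section{Arithmetic increments: passing to the profinite integers}\label{s:arith}

Together with Proposition \ref{p:cont}, the next result completes the proof of Theorem \ref{incr}.

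\begin{proposition}\label{p:arith}
If $g_j$ is given by \eqref{arith}, then $\|\sup_{N\in\D_Q}|\tilde A_N^{w_N}(g_1,\dots,g_k)|\|_1\lesssim Q^{-c}$.
\end{proposition}

We begin with three lemmas. The first is a simple form of the sampling inequalities in \cite{Tao}.

\begin{lemma}[Sampling]\label{samp}
Let $G\in\cT_Y$ with $Y\ge2$. If $p$ is even and $L\ge Y^{C_p}$, then $\|G\|_{L^p([L])}$ is comparable to $\|G\|_p$. If $2\le r\le4$ and $L\ge Y^C$, then $\|G\|_{L^r([L])}\lesssim Y^\eps\|G\|_r$.
\end{lemma}

\begin{proof}
The frequencies of $|G|^p$ have denominators at most $Y^p$, and its Fourier coefficients have sum at most $(Y\|G\|_2)^p$ in modulus. So $\E_{y\in[L]}|G(y)|^p=\|G\|_p^p+O(Y^{2p}L^{-1}\|G\|_2^p)$, which is the first claim.

Letting $M\to\infty$ in Theorem \ref{quoted}(iii) shows that the orthogonal projection onto $\cT_Y$ has norm $O(Y^\eps)$ on $L^4(\Zh)$. Compose it with restriction to $[L]$, and interpolate between the exponents $2$ and $4$.
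\end{proof}

\begin{lemma}[Size of the frozen functions]\label{size}
Let $|f|\le1$ and $G(y)=\sum_{\beta\in\cR_Q}e(\beta y)S_{\beta,M}f(x)$. For all $p<\infty$ and $\eps>0$ we have $\|G\|_p\lesssim Q^\eps$, uniformly in $x$, provided that $M\ge Q^{C_{p,\eps}}$.
\end{lemma}

\begin{proof}
We may enlarge $p$, so assume that it is even and at least $4/\eps$. For $y\in[M/Q^2]$, \eqref{freeze} gives $G(y)=\Pi_{Q,M}f(T^yx)+O(1)$. Truncating the sequence $m\mapsto f(T^mx)$ to $|m|\le QM$ changes the right side by $O(1)$. Theorem \ref{quoted}(iii) on $\ell^p(\Z)$ then gives $\E_{y\in[M/Q^2]}|G(y)|^p\lesssim Q^4$. Now apply Lemma \ref{samp}.
\end{proof}

For $F$ as in Proposition \ref{line}, define an operator on $\Zh$ by
\[
\mathrm B(G_1,\dots,G_k)(y):=\int_{\Zh}F(n)\prod_{i=1}^kG_i(y+P_i(n))\,dn.
\]

\begin{lemma}[Bounds for the model operator]\label{model}
There are $r\in(2,3)$ and $p<\infty$, depending only on the polynomials, such that the following hold for $G_1,\dots,G_k\in\cT_Q$.
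\begin{itemize}
\item[(i)] For each $l$, $\|\mathrm B(G_1,\dots,G_k)\|_r\lesssim\|G_l\|_2\prod_{i\ne l}\|G_i\|_p$.
\item[(ii)] If some $G_j$ is orthogonal to $\cT_{Q/2}$, then $\|\mathrm B(G_1,\dots,G_k)\|_r\lesssim Q^{-c}\prod_i\|G_i\|_p$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathrm A_iG(y)=\int G(y+P_i(n))\,dn$. By the standard bound for complete exponential sums, the symbol of $\mathrm A_i$ is $O(q^{-c})$ at fractions with denominator $q$. So the part of $\mathrm A_i$ with $Y/2<q\le Y$ has norm $O(Y^{-c})$ on $L^2$, and norm $O(Y^2)$ from $L^1$ to $L^\infty$. Interpolating and summing over dyadic $Y$, we find $s<2$ such that every $\mathrm A_i$ maps $L^s$ to $L^{s'}$.

Put $t=2/s>1$. For large $p$, H\"older's inequality gives
\[
|\mathrm B(G_1,\dots,G_k)|\le(\mathrm A_l|G_l|^t)^{1/t}\prod_{i\ne l}(\mathrm A_i|G_i|^p)^{1/p}.
\]
The first factor has $L^{ts'}$ norm $O(\|G_l\|_2)$, and $ts'>2$. This proves (i) for any $r\in(2,\min(3,ts'))$ and large $p$.

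For (ii), apply Theorem \ref{weyl} on a finite cyclic group through which all the $G_i$ factor, with weight $F$ and $R=Q/2$. For large $N$, the function $G_j$ has no spectrum in $\mathfrak M(R,N^{d_j})$. The integers are equidistributed in $\Zh$ and $F$ is continuous almost everywhere, so letting $N\to\infty$ gives
\[
\|\mathrm B(G_1,\dots,G_k)\|_1\lesssim Q^{-c_0}\prod_i\|G_i\|_{2k}.
\]
Combine this with the trivial bound $\|\mathrm B(G_1,\dots,G_k)\|_4\le\prod_i\|G_i\|_{4k}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:arith}]
Take
\[
Z=Q^{B_1+2k+1},\qquad H=Q^{1/(4A)},\qquad L=\lfloor\exp(Q^{1/A})/Z\rfloor,
\]
and let $F$ be given by Proposition \ref{line}. Fix $2<\rho<\rho'<r$, with $r$ as in Lemma \ref{model}. Suprema over $N$ are taken in $\D_Q$. We can write $g_i=\sum_{\beta\in\Sigma_i}S_{\beta,M_i}f_i$, where $\Sigma_j=\cR_Q\setminus\cR_{Q/2}$, each other $\Sigma_i$ is $\cR_Q$ or $\cR_{Q/2}$, and $N^{d_i}/M_i\le Q^{B_1}$ does not depend on $N$.

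\emph{Step 1: freezing on short intervals.} Let $u_{N,\tau}=\log N-\tau h$ for $0\le\tau\le Z$. The functions $h(\varphi*\varphi)(u_{N,\tau}-\cdot)$ sum to $1$ on $[\log(N/2),\log N]$. So any bounded sequence $a$ satisfies
\[
\Big|\frac1N\sum_{N/2<n\le N}a(n)\Big|\lesssim\E_\tau|\cL_{u_{N,\tau}}(a)|+\frac{\|a\|_\infty}Z.
\]
Fix $\tau$, write $u_N=u_{N,\tau}$ and $m_{i,N}=P_i(\lfloor e^{u_N}\rfloor)$, and define
\[
G_{i,N}^x(y):=\sum_{\beta\in\Sigma_i}e(\beta(y-m_{i,N}))\,S_{\beta,M_i}f_i(T^{m_{i,N}}x),\qquad
a^x_{N,y}(n):=\prod_{i=1}^kG^x_{i,N}(y+P_i(n)).
\]
Then $a^x_{N,y}\in\cT_Z$. For $y\in[L]$ and $n$ in the support of $\cL_{u_N}$ we have $|y+P_i(n)-m_{i,N}|\lesssim N^{d_i}/Z$. So \eqref{freeze} gives
\[
\prod_{i=1}^kg_i(T^{y+P_i(n)}x)=a^x_{N,y}(n)+O(Q^{2k+B_1}/Z)=a^x_{N,y}(n)+O(Q^{-1}).
\]
As $T$ preserves $\mu$, it suffices to prove, uniformly in $\tau$, that
\begin{equation}\label{goal}
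\int_X\E_{y\in[L]}\sup_N|\cL_{u_N}(w_Na^x_{N,y})|\,d\mu(x)\lesssim Q^{-c}.
\end{equation}

By \eqref{Nbig} we have $\log N\ge H^4$. So $w-w_N$ is supported on a set of $\cL_{u_N}$-mass $O(H^{-2})$. Cauchy--Schwarz and Proposition \ref{line} give
\begin{equation}\label{split}
|\cL_{u_N}(w_Na^x_{N,y})|\lesssim|b_N(y)|+H^{-1/10}e_N(y)^{1/2},
\end{equation}
where $b_N:=\mathrm B(G^x_{1,N},\dots,G^x_{k,N})$ and $e_N(y):=\|a^x_{N,y}\|_2^2$. Both $b_N$ and $e_N$ lie in $\cT_{Q^{2k}}$. By Lemma \ref{size}, $\|G_{i,N}^x\|_p\lesssim Q^\eps$ for any fixed $p$ and $\eps$.

\emph{Step 2: variation in $N$.} Put $V(x):=\sum_i\|(G^x_{i,N})_N\|_{V^\rho(L^2(\Zh))}$. We claim that
\begin{equation}\label{var}
\|V\|_{L^2(X)}\lesssim\log Q.
\end{equation}
The coefficient of $e(\beta y)$ in $G^x_{i,N}$ is obtained by applying to $f_i$ the symbol $e(m_{i,N}\theta)\eta(M_i\theta)$, where $\theta=\xi-\beta$. We may replace $f_i$ here by its spectral projection $f_{i,\beta}$ to $|\theta|\le1/(4Q^2)$, and these projections are orthogonal. The $M_i$ form a geometric progression as $N$ varies, and $|m_{i,N}|\lesssim Q^{B_1}M_i$. Hence
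\[
\sum_N\big|e(m_{i,N}\theta)\eta(M_i\theta)-\E_{m\in[M_i]}e(m\theta)\big|^2\lesssim\log Q.
\]
The averages $\E_{m\in[M_i]}e(-\beta m)T^mf_{i,\beta}$ are covered by Theorem \ref{quoted}(iv), applied on the product of $X$ with a finite rotation. So the $\rho$-variation of the $\beta$th coefficient has $L^2(X)$ norm $O(\|f_{i,\beta}\|_2\log Q)$. Since $\rho\ge2$, Minkowski's inequality bounds the variation of $G^x_{i,N}$ by the $\ell^2$ sum of the variations of its coefficients. This proves \eqref{var}.

\emph{Step 3: the main term.} Fix $x$. Lemmas \ref{model} and \ref{samp} give
\[
\|b_N\|_{L^r([L])}\lesssim Q^{-c},\qquad
\|b_N-b_{N'}\|_{L^r([L])}\lesssim Q^\eps\sum_i\|G^x_{i,N}-G^x_{i,N'}\|_2,
\]
where $c$ does not depend on $\eps$. Therefore
\[
\|(b_N)\|_{V^{\rho'}(L^r([L]))}\lesssim Q^{-c(1-\rho/\rho')}(Q^\eps V(x))^{\rho/\rho'}.
\]
For small $\eps$, Theorem \ref{quoted}(v) yields
\begin{equation}\label{mainterm}
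\E_{y\in[L]}\sup_N|b_N(y)|\lesssim Q^{-c}(1+V(x)).
\end{equation}

\emph{Step 4: the error term.} By H\"older's inequality and Lemma \ref{samp}, $\|e_N\|_{L^p([L])}\lesssim Q^\eps$ for every fixed even $p$. We also have the crude bound
\[
\|e_N-e_{N'}\|_\infty\lesssim Q^{4k}\sum_i\|G^x_{i,N}-G^x_{i,N'}\|_2.
\]
Select scales in increasing order, choosing a new one whenever the right side, taken against the last scale chosen, exceeds $1$. This gives $O((1+Q^{4k}V(x))^\rho)$ scales, and every $e_N$ is within $O(1)$ of its value at one of them. Bounding a supremum by an $\ell^p$ sum, with $p$ large in terms of $\eps$, we obtain
\begin{equation}\label{errterm}
\E_{y\in[L]}\sup_Ne_N(y)^{1/2}\lesssim Q^{\eps}(1+Q^{4k}V(x))^{\rho/p}\lesssim Q^{2\eps}(1+V(x)).
\end{equation}

Choose $\eps$ so that $Q^{2\eps}\le H^{1/20}$. Inserting \eqref{mainterm} and \eqref{errterm} into \eqref{split}, and integrating with \eqref{var}, gives \eqref{goal}.
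\end{proof}

This proves Theorem \ref{incr}, and with it Theorems \ref{reduced} and \ref{main}.

\end{document}
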